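\documentclass[reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Boh}{\mathcal{O}}
\newcommand{\val}[1]{\langle #1\rangle}

\begin{document}

\title[S-curves and the finite-gap ansatz]{S-curves and the finite-gap ansatz for the semiclassical focusing NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

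\begin{abstract}
The solution of the semiclassical focusing nonlinear Schr\"odinger equation with initial value $\sech x$ is expected to look everywhere like a finite-gap solution, whose genus grows through an infinite cascade of caustics. Earlier analyses stop near the second caustic, because the S-curves that they require were not known to exist at later times. In this paper we treat all times. We prove that the solution is bounded by $C(1+|t|)$, uniformly in the semiclassical parameter, and that at every point of space-time all of its local limits are finite-gap solutions. Their spectral curves have a common normalization, which comes from a uniquely determined system of S-curves and is a global weak solution of the Whitham equations. Its genus is at most $C(1+|t|)$ and is unbounded as $t\to\infty$. The proof is based on a difference equation in the spectral variable.
\end{abstract}

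\maketitle
\tableofcontents

\section{Introduction}

Curves with the {\it S-property} go back to Stahl \cite{St} and to Gonchar and Rakhmanov \cite{GR}. They are the steepest descent contours of non-hermitian asymptotic problems, and their existence is usually the main difficulty in such a problem. Following the max-min approach of Rakhmanov \cite{Ra}, Kuijlaars and Silva \cite{KS} proved existence in every polynomial external field, with no assumption on the equilibrium measure. Among the situations that still lack an existence theory they mention those with upper constraints, which arise from discrete data.

A prominent problem with discrete data is the limit $\e\to0$ in
\begin{equation}\label{nls}
i\e\psi_t+\frac{\e^2}{2}\psi_{xx}+|\psi|^2\psi=0,\qquad \psi(x,0)=\sech x .
\end{equation}
Satsuma and Yajima \cite{SY} showed that the solution $\psi_\e$ contains about $1/\e$ solitons. In contrast with the Lax-Levermore theory \cite{LL}, the modulation equations are elliptic, and conservation of energy bounds the amplitude only by $C/\e$. Nevertheless, computations by Miller and Kamvissis \cite{MK} show regions of orderly multiphase oscillations, separated by curves called {\it caustics}. The assertion that $\psi_\e$ is locally close to a finite-gap solution is known as the {\it finite-gap ansatz}.

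For integer $1/\e$, Kamvissis, McLaughlin and Miller \cite{KMM} justified the ansatz wherever a suitable $g$-function exists, studied the first caustic, and related the $g$-function to a max-min problem for Green energy. Kamvissis and Rakhmanov \cite{KR} solved this max-min problem. They obtained an S-curve when the maximizer avoids the segment that carries the eigenvalues, and they discuss in an addendum how to drop this assumption. Lyng and Miller \cite{LM} found, partly by numerical means, that the second caustic is caused by the discreteness of the spectrum and cannot be seen with the single external field of \cite{KMM}. To our knowledge, the behavior at later times and the conjecture that there are infinitely many caustics have remained open, see the discussion in \cite{BO}. Results for all times were obtained by Tovbis, Venakides and Zhou \cite{TVZ} for chirped data that contain no solitons.

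The aim of this work is to describe the local structure of $\psi_\e$ at every point $(x,t)$, as $\e\to0$ through all real values. We prove a bound on the amplitude that is uniform in $\e$, the finite-gap ansatz, the existence and uniqueness of the underlying S-curves, and the unboundedness of the genus.

We do not use a max-min problem. Our starting point is that the Jost solutions satisfy a difference equation in the spectral variable with entire coefficients. Equations of this kind are familiar for discrete orthogonal polynomials \cite{BB}, and the limiting quadratic equation resembles the discrete loop equations of \cite{BGG}. It takes the place of the algebraic equation for the Cauchy transform in \cite{KS}. We also borrow two ideas from the theory of harmonic maps: the distance between two harmonic maps to a tree is subharmonic \cite{GS}, and WKB limits give rise to such maps \cite{KNPS}. No result from that theory is needed.

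The method relies on the special initial value in \eqref{nls}. It determines the spectral curve of the local limits, but it gives neither their phases nor a rate of convergence.

\section{Background and statement of the main results}

Throughout, $0<\e\le1$ and $C$ denotes a positive constant, which is absolute unless we say otherwise. We write $\C_+$ for the open upper half-plane, $D_r(\la_0)=\{\la \mid |\la-\la_0|<r\}$ and $\partial=\partial/\partial\la$. Vectors carry the Euclidean norm and matrices the operator norm, $e_1,e_2$ is the standard basis, and $\sigma_3=\diag(1,-1)$.

\subsection{Notions from scattering theory}

The facts in this subsection can be found in \cite{ZS,FT,SY}. The solution $\psi=\psi_\e$ is an even Schwartz function of $x$ for every $t$. The equation in \eqref{nls} is the compatibility condition of $\e f_x=Uf$ and $\e f_t=Vf$, where
$$
U=-i\la\sigma_3+Q,\quad Q=\begin{pmatrix}0&\psi\\-\bar\psi&0\end{pmatrix},\quad
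V=\la U+\frac i2\begin{pmatrix}|\psi|^2&\e\psi_x\\ \e\bar\psi_x&-|\psi|^2\end{pmatrix}.
$$
The fundamental solution $S(x,t,\la)$ with $S(0,0,\la)=I$ is entire in $\la$, has determinant one, and satisfies $S(\bar\la)^*=S(\la)^{-1}$.

Put $\theta=\la x+\la^2t$. For $\im\la\ge0$, the {\it Jost solutions} $f_1=m_1e^{-i\theta/\e}$ and $f_2=m_2e^{i\theta/\e}$ solve both equations and are fixed by $m_1\to e_1$ as $x\to-\infty$ and $m_2\to e_2$ as $x\to+\infty$. They are holomorphic in $\C_+$ and continuous up to $\R$. Since $|m_1|$ decreases and $|m_2|$ increases with $x$, we have $|m_j|\le1$. The determinant $a=\det(m_1,m_2)$ is
\begin{equation}\label{a}
a(\la)=\frac{\Gamma(\frac12-\frac{i\la}\e)^2}{\Gamma(\frac12-\frac{i\la-1}\e)\,\Gamma(\frac12-\frac{i\la+1}\e)}
=\prod_{k\ge0}\left(1+\frac1{(\la+i\e(k+\frac12))^2}\right).
\end{equation}
On the real line $|a|\ge|\tanh(\pi\la/\e)|$. The zeros of $a$ in $\C_+$ are simple. They are the {\it eigenvalues} $\la_j=i-i\e(j-\frac12)$, $1\le j<\frac1\e+\frac12$. Off the imaginary axis, $\e\log|a|$ tends to
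$$
\beta(\la)=\int_0^1\log\left|\frac{\la-is}{\la+is}\right|ds,
$$
which is continuous and vanishes on $\R\cup\{\infty\}$.

Let $\Pi$ be the projection onto $m_1$ along $m_2$, so that $\|\Pi\|=|m_1||m_2|/|a|$. As $\la\to\infty$ in $\overline{\C_+}$ it has an asymptotic expansion $\sum_{k\ge0}\Pi_k\la^{-k}$, in which
\begin{equation}\label{recursion}
\Pi_0=\diag(1,0),\quad \psi=-2i(\Pi_1)_{12},\quad \e\partial_x\Pi_k=-i[\sigma_3,\Pi_{k+1}]+[Q,\Pi_k].
\end{equation}

\subsection{Finite-gap solutions}

\begin{definition}
A smooth bounded solution $\hat\psi(X,T)$ of the equation in \eqref{nls} with $\e=1$ is a {\it finite-gap solution} if there is a traceless matrix polynomial $L(\la;X,T)=\la^N\sigma_3+\Boh(\la^{N-1})$, nowhere equal to the zero matrix, such that $L_X=[U,L]$ and $L_T=[V,L]$. We call $P=-\det L$ its {\it spectral polynomial}.
\end{definition}

The polynomial $P$ does not depend on $X,T$. If its zeros are simple, then $\hat\psi$ is one of the quasi-periodic solutions given by theta functions of the curve $y^2=P(\la)$, see \cite{Pr}. Multiple zeros allow for solitons and breathers on such a background, like those found at the gradient catastrophe in \cite{BT}.

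Let $R$ be a monic real polynomial of degree $2\mathfrak g+2$ with simple non-real zeros. The Riemann surface $\mathcal R$ of $y^2=R(\la)$ has genus $\mathfrak g$ and two points $\infty^\pm$, where $y\sim\pm\la^{\mathfrak g+1}$. There are unique harmonic functions $\im p$ and $\im\Omega$ on $\mathcal R\setminus\{\infty^\pm\}$ such that $\im p\mp\im\la$ and $\im\Omega\mp\im\la^2$ are harmonic at $\infty^\pm$ and vanish at $\infty^+$. They are the imaginary parts of the {\it quasi-momentum} and the {\it quasi-energy}. We define the real number $\mathcal I$ by
$$
\im p=\im\left(\la+\frac{\mathcal I}{2\la}\right)+\Boh(\la^{-2})\quad\text{near }\infty^+.
$$

\subsection{The class of admissible $g$-functions}

The function $q=-ie^{\pi(\la-i)/\e}$ equals $(-1)^j$ at $\la_j$. Put
$$
z=q^2,\qquad Y=(f_1,qf_2),\qquad E(z)=\begin{pmatrix}1&(1-z)^{-1}\\0&-(1-z)^{-1}\end{pmatrix}.
$$
The eigenvalues are the points of the segment $(0,i)$ where $z=1$. We will see that the two columns of $Y$ agree at these points, so that $YE(z)$ is holomorphic and invertible near $(0,i)$. The works \cite{KMM,LM} use a few odd powers of $q$ to interpolate the signs $(-1)^j$. We allow all rational functions of $z$ at once, and we describe the growth of $Yh(z)$ for every vector $h\in\C(z)^2$.

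For a rational function $r\ne0$ define a continuous function of $\la$ by
$$
\val r(\la)=\begin{cases}2\pi (\deg r)\re\la,&\re\la\ge0,\\ 2\pi(\ord_0r)\re\la,&\re\la\le0,\end{cases}
$$
where $\deg r=-\ord_\infty r$, and put $\val0=-\infty$. Then $\e\log|r(z)|\to\val r$ off the imaginary axis. We have $\val{rs}=\val r+\val s$ and $\val{r+s}\le\max(\val r,\val s)$, and $\val r$ is convex if $r$ is a Laurent polynomial. Finally put $b=\beta+\pi\re\la$, which is the limit of $\e\log|\det Y|$.

\begin{definition}
A {\it chart} consists of a disc $O\subset\C_+\setminus\{i\}$, a matrix $H\in GL_2(\C(z))$ and harmonic functions $g_1,g_2$ in $O$ such that
\begin{enumerate}[i)]
\item $g_1+g_2=b+\val{\det H}$;
\item if $O$ meets $(i,i\infty)$ then $H\in GL_2(\C[z,z^{-1}])$, and if $O$ meets $(0,i)$ then $E^{-1}H\in GL_2(\C[z,z^{-1}])$.
\end{enumerate}
A {\it $g$-system} for $(x,t)$ is a family of functions $u_h$, $h\in\C(z)^2\setminus\{0\}$, on $\C_+$ minus a closed discrete set, such that every point of this domain lies in a chart in which
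\begin{equation}\label{chart}
u_h=\max_{j=1,2}\left(g_j+\val{(H^{-1}h)_j}\right)\quad\text{for all }h,
\end{equation}
and such that
\begin{equation}\label{normalization}
u_{e_1}\le\im\theta,\qquad u_{e_2}\le\pi\re\la-\im\theta .
\end{equation}
Two $g$-systems that agree off a discrete set are identified.
\end{definition}

Note that $\e$ does not appear in this definition.

\subsection{The main theorems}

\begin{thm}\label{main}
There is an absolute constant $C$ for which the following hold.
\begin{enumerate}[i)]
\item $|\psi_\e(x,t)|\le C(1+|t|)$ for all $(x,t)\in\R^2$ and $0<\e\le1$.
\item For every $(x,t)\in\R^2$ there is a monic real polynomial $R=R_{x,t}$ with the following properties. Its zeros are simple, non-real and of modulus less than $C$, and its degree is $2\mathfrak g(x,t)+2$ with $\mathfrak g(x,t)$ even. If $\e_n\to0$ and $(x_n,t_n)\to(x,t)$, then the sequence
\begin{equation}\label{rescaled}
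(X,T)\mapsto\psi_{\e_n}(x_n+\e_nX,\,t_n+\e_nT)
\end{equation}
is relatively compact in $C^\infty(\R^2)$. Each of its limits is a finite-gap solution, with a spectral polynomial $P$ that is $R$ times a square and has degree at most $C(1+|t|)$.
\item Let $p,\Omega,\mathcal I$ be associated with $R_{x,t}$, and let $\la\in\C_+$, $|\la|\ge C$, lie on the sheet of $\infty^+$. Then $\im p(\la)$, $\im\Omega(\la)$ and $\mathcal I$ are continuous in $(x,t)$, and the Whitham equations
\begin{equation}\label{whitham}
\partial_t\im p=\partial_x\im\Omega
\end{equation}
hold on $\R^2$ in the sense of distributions. For each $t$, the weak limit of $|\psi_\e(\cdot,t)|^2$ is $\mathcal I(\cdot,t)$.
\item $\max_{|x|\le2}\mathfrak g(x,t)\to\infty$ as $t\to\infty$.
\end{enumerate}
\end{thm}

The form \eqref{whitham} of the modulation equations is that of \cite{FFM}. By ii) and iv) the genus is bounded on bounded time intervals and takes infinitely many values. In this sense there are infinitely many caustics.

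The second theorem identifies $R$. We use $G^\mu(\la)=\int\log|\frac{\la-\bar\zeta}{\la-\zeta}|\,d\mu(\zeta)$ to denote the Green potential of a measure $\mu$ on $\C_+$.

\begin{thm}\label{scurves}
For every $(x,t)\in\R^2$ there is exactly one $g$-system, and it has the following properties.
\begin{enumerate}[i)]
\item As $\e\to0$, $\e\log|Yh(z)|\to u_h$ locally uniformly off the imaginary axis and a discrete set.
\item We have $u_{e_1}=\im\theta-G^\mu$ for a positive measure $\mu$ with bounded support. There is a real entire function $F$ such that
$$
\omega(\la)=\Big(\la+\frac1\la\Big)\exp\left(x+2t\la+i\int\Big(\frac1{\la-\zeta}-\frac1{\la-\bar\zeta}\Big)d\mu(\zeta)\right)
$$
satisfies
\begin{equation}\label{quadratic}
\omega^2-F\omega-(\la^2+1)=0\quad\text{a.e.\ in }\C_+.
\end{equation}
The discriminant $\mathcal D=F^2+4(\la^2+1)$ is $R_{x,t}$ times the square of an entire function.
\item Off the imaginary axis and a finite set, $\supp\mu$ is locally an analytic arc. On each such arc there is an odd integer $k$ for which $\mu$ has the S-property in the external field $\varphi_k=\beta+k\pi\re\la-2\im\theta$, that is,
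$$
G^\mu+\frac12\varphi_k=0,\qquad \frac{\partial}{\partial n_+}\Big(G^\mu+\frac12\varphi_k\Big)=\frac{\partial}{\partial n_-}\Big(G^\mu+\frac12\varphi_k\Big),
$$
where $n_\pm$ are the two unit normals.
\item If every multiple zero of $\mathcal D$ in $\C_+$ lies in a chart of the $g$-system, then $P=R$ for all limits of \eqref{rescaled}. They are then theta function solutions of genus $\mathfrak g(x,t)$.
\end{enumerate}
\end{thm}

The external field of \cite{KMM,KR} corresponds to $|k|=1$. At $t=0$ we have $F=2\la\sinh x$ and $R=\la^2+\sech^2x$. The hypothesis in iv) is the analogue of regularity for an equilibrium measure. We expect it to hold for generic $(x,t)$, but we do not prove this. All other assertions are unconditional.

\subsection{Overview of the rest of the paper}

In Section \ref{sec:apriori} we derive the difference equation and bound its coefficient matrix uniformly in $\e$. This is the central estimate, and it gives the bound on the amplitude. In Section \ref{sec:local} we show that the limits of the coefficient matrix produce the polynomials $L$. Section \ref{sec:g} contains the proof of Theorem \ref{scurves}, which shows in particular that $R$ does not depend on a subsequence. The proof of Theorem \ref{main} is completed in Section \ref{sec:proof}.

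\section{A priori estimates}\label{sec:apriori}

\subsection{The difference equation}

Define
$$
A(x,t,\la)=S\Big(x,t,\la+\frac{i\e}2\Big)\begin{pmatrix}\la&i\\-i&-\la\end{pmatrix}S\Big(x,t,\la-\frac{i\e}2\Big)^{-1}.
$$
This matrix is entire in $\la$, with $\det A=-(\la^2+1)$ and $A(\bar\la)^*=A(\la)$. Put $c(\la)=\la+1/\la$ and $B(\la)=A(\la+i\e/2)/c(\la+i\e/2)$.

\begin{prop}\label{difference}
For $\im\la\ge0$, $\la\ne\la_1$, we have
$$
f_1(\la+i\e)=B(\la)f_1(\la),\qquad f_2(\la+i\e)=-B(\la)f_2(\la).
$$
Moreover $f_1(\la_j)=(-1)^jf_2(\la_j)$ at every eigenvalue.
\end{prop}

\begin{proof}
The Jost solutions are propagated by $S$, so we may take $t=0$. Write $\la_\pm=\la\pm i\e/2$. The matrix
$$
\la\sinh x\,I+i\cosh x\,U=\begin{pmatrix}\la e^x&i\\-i&-\la e^{-x}\end{pmatrix}
$$
solves $\e A_x=U(\la_+)A-AU(\la_-)$, so it is $A(x,0,\la)$. It maps solutions of the $x$-equation at $\la_-$ to solutions at $\la_+$. For $\im\la\ge\e/2$, the $x$-equation gives
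$$
m_1(x,0,\la_-)=\Big(1+\Boh(e^{2x}),\ \frac{e^x}{i\la}+\Boh(e^{3x})\Big)^T,\qquad x\to-\infty.
$$
Comparing asymptotics we find $Af_1(\la_-)=c(\la)f_1(\la_+)$. Let $\sigma_1$ be the matrix that exchanges the two coordinates. Then $f_2(x)=\sigma_1f_1(-x)$ and $\sigma_1A(x)\sigma_1=-A(-x)$, so that $Af_2(\la_-)=-c(\la)f_2(\la_+)$.

Since $c(i)=0$, the vector $f_1(0,0,\la_1)$ lies in the kernel of $A(0,0,i)$, which is spanned by $(1,-1)^T$. Hence $f_2=-f_1$ at $\la_1$. The difference equations give the other signs by induction.
\end{proof}

Since $q(\la+i\e)=-q(\la)$, it follows that $Y(\la+i\e)=B(\la)Y(\la)$. With $\xi(\la)=x+2t(\la+i\e/2)$ we can also write
\begin{equation}\label{Bm}
B(\la)m_j(\la)=\omega_j\,m_j(\la+i\e),\qquad j=1,2,
\end{equation}
where $\omega_1=e^{\xi}$ and $\omega_2=-e^{-\xi}$. Put
$$
v_j=\log|m_j|,\qquad v=v_1+v_2-\log|\det(m_1,m_2)|=\log\|\Pi\|.
$$
Comparing the logarithm of the product in \eqref{a} with an integral gives $\log|a|=\beta/\e+\Boh(1)$ for $|\la|\ge2$. Thus
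\begin{equation}\label{trivial}
0\le v,\,-v_1,\,-v_2\le-\log|a|\le C+\frac{C\im\la}{\e|\la|^2},\qquad |\la|\ge2,\ \im\la\ge0 .
\end{equation}
Our goal is to remove the factor $1/\e$ from the bound for $v$ when $|\la|$ is large.

\subsection{A local estimate}

In this subsection $m_1,m_2$ are arbitrary linearly independent holomorphic vectors, with $v_j$ and $v$ defined as above. We call a point $\la$ {\it $\eta$-slow} if
$$
|m_j(\la+i\e)-m_j(\la)|\le\eta|m_j(\la)|,\qquad j=1,2.
$$
At a slow point, \eqref{Bm} makes the $m_j$ approximate eigenvectors of $B$, which keeps them apart.

\begin{lem}\label{pointwise}
Suppose that \eqref{Bm} holds at an $\eta$-slow point, for some matrix $B$ and non-zero numbers $\omega_j$ with $|\omega_1-\omega_2|\ge2\eta(|\omega_1|+|\omega_2|)$. Then at this point
$$
e^v\le\frac2\eta\left(1+\frac{\|B\|}{|\omega_1|+|\omega_2|}\right).
$$
\end{lem}

\begin{proof}
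Choose unit multiples $n_j$ of $m_j$ with non-negative inner product. Then $|n_1-n_2|\le2e^{-v}$ and $|Bn_j-\omega_jn_j|\le\eta|\omega_j|$. Subtracting, we get $|\omega_1-\omega_2|\le2e^{-v}(\|B\|+|\omega_2|)+\eta(|\omega_1|+|\omega_2|)$.
\end{proof}

The next lemma shows that a bound at the slow points is enough.

\begin{lem}\label{local}
There is an absolute $\eta_0>0$ such that the following holds for $0<\eta\le\eta_0$ and $\Lambda\ge1$. Let $m_1,m_2$ be holomorphic on $\overline{D_r(\la_0)}$, with $|m_j|\le1$ and $|\det(m_1,m_2)|\ge e^{-\eta^2r/\e}$. Let $\mathcal N$ be a set that occupies at most a fraction $\eta$ of the area of every disc centered at $\la_0$. If $v\le\Lambda$ at all $\eta$-slow points outside $\mathcal N$, then $v(\la_0)\le2\Lambda$.
\end{lem}

\begin{proof}
Write $D_s=D_s(\la_0)$, $M=\eta^2r/\e$ and $\Theta(s)=\max_{\overline{D_s}}v$. We have $-M\le v_j\le0\le v\le M$. We may assume $v(\la_0)\ge1$, so that $M\ge1$. Let $s_0>0$ be the largest $s\le r/16$ with $\Theta(s)\ge M(16s/r)^2$. Then
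\begin{equation}\label{stopping}
\Theta(s)\le M(16s/r)^2\quad\text{for }s_0\le s\le r,\quad\text{with equality at }s_0.
\end{equation}
In particular $1\le\Theta(s_0)\le16\eta^2s_0/\e$, so $s_0\ge\e$.

Let $\mu_j$ be the Riesz measure of $v_j$. That of $v$ is $\mu_1+\mu_2$, so Jensen's formula and \eqref{stopping} give
$$
\mu_j(D_s)\le C\Theta(2s)\le CM(s/r)^2,\qquad s_0\le s\le r/2 .
$$
In $D_{r/2}$ write $v_j$ as the sum of $\int_{D_{r/2}}\log(|\la-\zeta|/r)\,d\mu_j(\zeta)$ and a harmonic function. The modulus of the latter has mean at most $CM$, so its gradient is at most $CM/r$ in $D_{r/4}$. The mean of $|\la-\zeta|^{-1}$ over $\la\in D_{3s_0}$ is at most $C/\max(s_0,|\zeta-\la_0|)$. Summing over dyadic annuli, we see that the mean of $|\nabla v_j|$ over $D_{3s_0}$ is at most $CM/r$. The mean of $\Delta v_j$ over the same disc is at most $CM/r^2\le CM^2/r^2$. Now
$$
\frac{|m_j'|^2}{|m_j|^2}=|\nabla v_j|^2+\frac12\Delta v_j,
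$$
so the mean of $|m_j'|/|m_j|$ over $D_{3s_0}$ is at most $CM/r=C\eta^2/\e$.

Therefore $J_j(\la)=\int_0^\e(|m_j'|/|m_j|)(\la+is)\,ds$ has mean at most $C\eta^2$ over $D_{2s_0}$. By Gronwall's inequality, $\la$ is $\eta$-slow if $J_1,J_2\le\eta/2$. Hence $v\le\Lambda$ outside a fraction $C\eta$ of $D_{2s_0}$. Apply the submean inequality on the disc of radius $s_0$ around a point of $\overline{D_{s_0}}$ where $v=\Theta(s_0)$. Together with \eqref{stopping} it gives
$$
\Theta(s_0)\le\Lambda+C\eta\,\Theta(2s_0)\le\Lambda+4C\eta\,\Theta(s_0).
$$
For small $\eta_0$ we conclude that $v(\la_0)\le\Theta(s_0)\le2\Lambda$.
\end{proof}

\subsection{Bounds that are uniform in $\e$}

We return to the Jost solutions.

\begin{prop}\label{apriori}
There is an absolute constant $r_0\ge16$ such that, for all $x,t,\e$,
\begin{align}
v(\la)&\le C+C(1+|t|)/|\la|, && |\la|\ge r_0,\ \im\la\ge0, \label{vbound}\\
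\log\|A(\la)\|&\le|x|+C(1+|t|)(1+|\la|), && \la\in\C. \label{Abound}
\end{align}
\end{prop}

\begin{proof}
Let $K$ be the maximum of $v$ on $\{|\la|=r_0,\ \im\la\ge0\}$, with $r_0$ to be chosen below. We bound $A$ in terms of $K$, and then $K$ in terms of $A$.

Outside this half-circle $v$ is subharmonic and bounded, and on the real boundary it is at most $C$ by \eqref{trivial}. Estimating the harmonic measure of the half-circle, we get
\begin{equation}\label{decay}
v(\la)\le C+CKr_0/|\la|,\qquad|\la|\ge r_0,\ \im\la\ge0.
\end{equation}
From \eqref{Bm} we have
$$
\log\|B(\la)\|\le\log2+|\re\xi|+v(\la)+\max_j\big(v_j(\la+i\e)-v_j(\la)\big).
$$
Let $|\la|\ge4r_0$. If $0\le\im\la\le8\e$, then the last term is at most $C$ by \eqref{trivial}. Otherwise put $s=\frac12\im\la$. On $D_s(\la)$ the subharmonic functions $v_j$ satisfy $|v_j|\le Cs/\e$, so the mean of $|\nabla v_j|$ over $D_{3s/4}(\la)$ is at most $C/\e$. The mean of the last term over $D_{s/2}(\la)$ is then at most $C$. As $\log\|B\|$ is subharmonic, we obtain in both cases
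$$
\log\|B(\la)\|\le|x|+C|t||\la|+C+CKr_0/|\la| .
$$
By symmetry this controls $A$ on a circle $|\la|=r\ge5r_0$, except on the two arcs where $|\im\la|\le\e/2$. For these arcs we use $|\psi|\le C/\e$, which follows from conservation of mass and energy. The Hermitian parts of $U$ and $V$ have norms at most $|\im\la|$ and $|\im\la|(2|\re\la|+|\psi|)$. So the definition of $A$ gives
$$
\log\|A\|\le\log(1+r)+|x|+|t|(2r+C/\e)
$$
on the two arcs. Their harmonic measure at a point of $\overline{D_{r/2}(0)}$ is at most $C\e/r$. Hence
\begin{equation}\label{AK}
\log\|A(\la)\|\le|x|+C(1+|t|)r+CKr_0/r,\qquad|\la|\le r/2,\ r\ge5r_0 .
\end{equation}

We now show that $K\le C(1+|t|)$. If $\e|t|\ge1/10$ this follows from \eqref{trivial}, so assume $\e|t|<1/10$. The numbers $\omega_1=e^\xi$ and $\omega_2=-e^{-\xi}$ satisfy
$$
\left(\frac{|\omega_1-\omega_2|}{|\omega_1|+|\omega_2|}\right)^2=1-\frac{\sin^2\im\xi}{\cosh^2\re\xi}.
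$$
Let $\mathcal N$ be the set of $\la$ where this is less than $4\eta^2$. On $\mathcal N$, the point $\xi$ is within $C\eta$ of $i\pi(\mathbb Z+\frac12)$. Consider the discs $N_k=\{\la \mid |\xi-i\pi(k+\frac12)|<\frac14\}$, which are empty if $t=0$. If $\la_0$ lies in none of them, then $\mathcal N$ occupies at most a fraction $C\eta^2$ of any disc centered at $\la_0$. Fix an absolute $\eta\le\eta_0$ so small that this fraction is at most $\eta$.

Take such a $\la_0$ with $r_0/2\le|\la_0|\le2r_0$ and $s=\frac12\im\la_0\ge0$. By \eqref{trivial} we have $-\log|a|\le C_1+C_1s/(\e r_0^2)$ for $|\la-\la_0|\le s$, with $C_1$ absolute. Fix $r_0$ such that $C_1/r_0^2\le\eta^2/2$. If $\eta^2s/\e\le2C_1$, then $v(\la_0)\le2C_1$. Otherwise Lemma \ref{local} applies on $D_s(\la_0)$, with $\Lambda$ supplied by Lemma \ref{pointwise} and \eqref{AK}. Since $|\omega_1|+|\omega_2|\ge e^{|x|-2|t||\la|}$, the term $|x|$ cancels, and we find
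\begin{equation}\label{KA}
v(\la_0)\le C(1+|t|)r+CKr_0/r\qquad\text{for every }r\ge10r_0.
\end{equation}
If $N_k$ meets $\overline{\C_+}$, then its radius is at most a fifth of the imaginary part of its center. If it meets our half-circle, it therefore lies in $\C_+\cap\{r_0/2\le|\la|\le2r_0\}$, and \eqref{KA} extends to it by the maximum principle. So the right-hand side of \eqref{KA} bounds $K$. Taking for $r$ a large absolute multiple of $r_0$, we get $K\le C(1+|t|)$. The proposition now follows from \eqref{decay} and \eqref{AK}.
\end{proof}

\begin{cor}\label{amplitude}
For every $k\ge0$ there is a constant $C_k$, depending only on $k$, such that $|(\e\partial_x)^k\psi_\e|\le C_k(1+|t|)^{k+1}$.
\end{cor}

\begin{proof}
Extend $\Pi$ to the lower half-plane as $\Pi(\bar\la)^*$. Its jump on the real line satisfies
\begin{equation}\label{jump}
\|\Pi-\Pi^*\|=(\|\Pi\|^2-1)^{1/2}\le|\sinh(\pi\la/\e)|^{-1}.
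\end{equation}
So the expansions at infinity in the two half-planes agree. By Cauchy's theorem, for $r\ge r_0$,
\begin{equation}\label{cauchy}
\left\|\Pi_k-\frac1{2\pi i}\oint_{|\la|=r}\la^{k-1}\Pi\,d\la\right\|\le\int_r^\infty\frac{s^{k-1}\,ds}{\sinh(\pi s/\e)}.
\end{equation}
For $r=r_0(1+|t|)$ we have $\|\Pi\|\le C$ on the circle by \eqref{vbound}, so that $\|\Pi_k\|\le C_k(1+|t|)^k$. The claim follows from \eqref{recursion} by induction on the number of derivatives.
\end{proof}

\section{Local limits}\label{sec:local}

Let $\e_n\to0$ and $(x_n,t_n)\to(x,t)$. By Corollary \ref{amplitude} and \eqref{nls}, the sequence \eqref{rescaled} is relatively compact in $C^\infty(\R^2)$. By \eqref{Abound}, the matrices $A(x_n,t_n,\cdot)$ form a normal family. We pass to a subsequence along which they converge to $\hat\psi$ and $\hat A$, respectively, and we put
$$
F=\tr\hat A,\qquad\mathcal D=F^2+4(\la^2+1).
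$$
On the real line $\hat A$ is Hermitian, so $F$ is real and $\mathcal D>0$ there.

\begin{prop}\label{finitegap}
The limit $\hat\psi$ is a finite-gap solution, with a matrix $L$ such that $\hat A-\frac12FI=F_1L(\cdot\,;0,0)$ for an entire scalar function $F_1$. Thus $\mathcal D=4F_1^2P$. The polynomial $P$ is real, has its zeros in $\overline{D_{r_0}(0)}$, and has degree at most $C(1+|t|)$. For $|\la|>r_0$ we have
\begin{equation}\label{LPi}
L=\sqrt P\,(2\hat\Pi-I),\qquad\|\hat\Pi\|\le e^{C(1+|t|)},
\end{equation}
where $\sqrt P\sim\la^N$ and $\hat\Pi(\la;X,T)$ is the limit of $\Pi$ at $(x_n+\e_nX,t_n+\e_nT)$.
\end{prop}

\begin{proof}
By \eqref{vbound}, a subsequence of $\Pi(x_n,t_n,\cdot)$ converges boundedly in $\{|\la|>r_0\}\setminus\R$ to a rank one projection $\hat\Pi$. By \eqref{jump} and Morera's theorem, $\hat\Pi$ is holomorphic across the real line. It is then holomorphic at infinity, and $\hat\Pi(\infty)=\diag(1,0)$ by \eqref{cauchy}. The relation $B(\la)\Pi(\la)=\Pi(\la+i\e)B(\la)$ shows that $\hat\Pi$ commutes with $\hat A$. Hence $\hat A-\frac12FI$ is a scalar multiple of $2\hat\Pi-I$ for $|\la|>r_0$, and it is not identically zero because $\mathcal D\not\equiv0$.

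The line spanned by $\hat A-\frac12FI$ defines a holomorphic map from $\C$ to the projective plane of traceless matrices. We have just seen that this map is holomorphic at infinity, so it is rational. It is therefore given by a unique matrix polynomial $L=\la^N\sigma_3+\Boh(\la^{N-1})$ without zeros, and $\hat A-\frac12FI=F_1L$ with $F_1$ entire. Uniqueness gives $L(\bar\la)^*=L(\la)$, so $P$ is real. For $|\la|>r_0$ the matrix $L$ is a non-zero multiple of $2\hat\Pi-I$. This proves \eqref{LPi} at $X=T=0$ and locates the zeros of $P$.

Let $\hat S(X,T,\la)$ be the fundamental solution for $\hat\psi$, which is the limit of those for \eqref{rescaled}. Then $\hat\Pi(\la;X,T)=\hat S\hat\Pi\hat S^{-1}$, and this matrix has the properties found above for $\hat\Pi$. Put $L(\la;X,T)=\hat SL\hat S^{-1}$. It is entire in $\la$ and satisfies \eqref{LPi}, so it is a polynomial with leading term $\la^N\sigma_3$. By construction it has no zeros and solves $L_X=[U,L]$ and $L_T=[V,L]$.

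It remains to count the zeros of $\mathcal D$ in $\overline{D_{r_0}(0)}$. By \eqref{Abound}, $\log|\mathcal D|\le2|x|+C(1+|t|)$ on $D_{4r_0}(r_0)$. At the real point $r_0$ the eigenvalues of $\hat A$ have opposite signs, so $\mathcal D\ge\|\hat A\|^2$. Moreover, \eqref{Bm} and \eqref{trivial} give $\log\|\hat A(r_0)\|\ge|x|-C(1+|t|)$. By Jensen's formula there are at most $C(1+|t|)$ zeros.
\end{proof}

\section{S-curves}\label{sec:g}

In this section constants may depend on everything except $n$.

\subsection{Uniqueness of the $g$-system}

\begin{prop}\label{unique}
There is at most one $g$-system for a given $(x,t)$.
\end{prop}

\begin{proof}
Given two systems $(u_h)$ and $(\tilde u_h)$, put $d=\sup_h(u_h-\tilde u_h)$. In charts,
$$
d=\max_{j,k}\left(g_j-\tilde g_k+\val{(H^{-1}\tilde H)_{jk}}\right),
$$
the supremum being attained at a column of $\tilde H$. Off the imaginary axis the last term is locally linear or $-\infty$. Near a point of the axis, $H^{-1}\tilde H$ is a Laurent polynomial and the last term is convex. So $d$ is subharmonic off a discrete set.

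From \eqref{chart} and condition i) for charts we have
$$
u_h\le\max_j(u_{e_j}+\val{h_j}),\qquad \tilde u_h+\tilde u_{h'}\ge b+\val{\det(h,h')}.
$$
Taking $h'=e_2$ and $h'=e_1$ and using \eqref{normalization}, we find $d\le-\beta$. Thus $d$ extends subharmonically to $\C_+$, and $d\le0$ by the maximum principle. Exchanging the two systems gives $u_h=\tilde u_h$.
\end{proof}

\subsection{Local solutions of the difference equation}

We need a local form of the complex WKB method for difference equations \cite{BF}. Our coefficients converge at an unknown rate, so we include a proof.

\begin{lem}\label{wkb}
Let $B_n$ be holomorphic $2\times2$ matrices that converge uniformly near $\la_0$ to a matrix with distinct non-zero eigenvalues $\omega_1,\omega_2$. On some disc around $\la_0$, the equation $W(\la+i\e_n)=B_n(\la)W(\la)$ has for large $n$ a solution
$$
W_n=Z_n\diag\big(e^{\Phi_{n,1}/\e_n},e^{\Phi_{n,2}/\e_n}\big),
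$$
where $Z_n$ and $\Phi_{n,j}$ are holomorphic and converge uniformly to an invertible matrix $Z$ and to functions $\Phi_j$ with $e^{i\Phi_j'}=\omega_j$.
\end{lem}

\begin{proof}
Take $\la_0=0$ and write $\e=\e_n$. By symmetry it is enough to construct the first column. Let $Z$ be a holomorphic matrix of eigenvectors of the limit, and put $\tilde B=Z(\la+i\e)^{-1}B_nZ(\la)$, $b_{jk}=\tilde B_{jk}/\tilde B_{11}$ and $\sigma=\omega_2(0)/\omega_1(0)$. The vector $Z\,(1,w)^Te^{\Phi/\e}$ is a solution if
\begin{align}
w(\la+i\e)-\sigma w(\la)&=b_{21}+(b_{22}-\sigma)w(\la)-b_{12}w(\la)w(\la+i\e),\label{riccati}\\
\Phi(\la+i\e)-\Phi(\la)&=\e\log(\tilde B_{11}+\tilde B_{12}w).\label{phase}
\end{align}

Let $\mathcal Z$ be the set of $\zeta\ne0$ with $e^{i\zeta}\in\{1,\sigma\}$. For a square $\Sigma$ with center $0$ and vertices on $|\la|=r$, the function $\mathsf h(\zeta)=\max_{\la\in\Sigma}\re(\zeta\la)$ is linear on each of the four quadrants cut out by two lines. Rotate $\Sigma$ so that these lines are not horizontal and miss $\mathcal Z$. Choose $\delta>0$ such that the closed discs of radius $\delta$ around the points of $\mathcal Z$ are disjoint and miss the lines. Let $\mathcal B$ be the union of the corresponding open discs, dilated by $1/\e$. Outside $\mathcal B$,
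\begin{equation}\label{multipliers}
\frac{1+|e^{i\e\zeta}|}{|e^{i\e\zeta}-\sigma|}\le C_0,\qquad\left|\frac{\e\zeta}{e^{i\e\zeta}-1}\right|\le C_0(1+|\zeta|),
\end{equation}
with $C_0$ independent of $r$ and $\e$.

The complex measures $\nu$ on $\C$ with finite norm $\int e^{\mathsf h}d|\nu|$ form a Banach algebra under convolution. We say that $\nu$ represents the function $\int e^{\zeta\la}d\nu(\zeta)$ on $\Sigma$. Cauchy's formula on the circle $|\zeta|=k/r$ represents $\la^k$ with norm at most $(er)^k$. Hence a bounded holomorphic function on $D_{3r}(0)$ is represented with norm at most an absolute multiple of its supremum.

On each disc of $\mathcal B$ we have $\mathsf h(\zeta)=\re(\zeta\la_*)$ for a vertex $\la_*$. For $\zeta$ in this disc, $e^{\zeta\la}$ is the integral of $e^{(\zeta-\zeta')\la_*}e^{\zeta'\la}$ over the boundary points $\zeta'$, with respect to harmonic measure at $\zeta$. This defines a linear contraction $\nu\mapsto\nu^\flat$ that removes all mass from $\mathcal B$ and preserves the represented function. By \eqref{multipliers}, the operators
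$$
K_0\nu=(e^{i\e\zeta}-\sigma)^{-1}\nu^\flat,\qquad K_1\nu=e^{i\e\zeta}K_0\nu
$$
have norm at most $C_0$. If $K_0\nu$ represents $w$, then $K_1\nu$ represents $w(\la+i\e)$, and $\nu$ represents the left-hand side of \eqref{riccati}. So \eqref{riccati} follows from
$$
\nu=b_{21}+(b_{22}-\sigma)*K_0\nu-b_{12}*K_0\nu*K_1\nu,
$$
where the coefficients stand for representing measures. For small $r$ and large $n$ the norm of $b_{22}-\sigma$ is below $1/(4C_0)$, while the norms of $b_{12}$ and $b_{21}$ tend to zero. The contraction principle gives a solution, and $w\to0$ uniformly on $\Sigma$.

After a further reduction of $r$, the logarithm in \eqref{phase} is represented by measures $\nu$ of bounded norm. Then \eqref{phase} is solved by
$$
\Phi(0)=0,\qquad \Phi'(\la)=\int\frac{\e\zeta}{e^{i\e\zeta}-1}e^{\zeta\la}\,d\nu^\flat(\zeta).
$$
By \eqref{multipliers}, $\Phi'$ is bounded on compact subsets of the interior of $\Sigma$, uniformly in $n$. Hence \eqref{phase} gives $i\Phi'\to\log\omega_1$.
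\end{proof}

\subsection{Existence of the $g$-system}

We keep the subsequence of Section \ref{sec:local} and write $Y_n$ for $Y$ at $(x_n,t_n)$ with $\e=\e_n$. Let $\mathcal E$ consist of $i$ and the zeros of $\mathcal D$.

\begin{prop}\label{exist}
There is a $g$-system on $\C_+\setminus\mathcal E$ such that $\e_n\log|Y_nh(z)|\to u_h$ locally uniformly off $\mathcal E$ and the imaginary axis. Its domain is covered by charts in which $e^{2i\partial g_1}$ and $e^{2i\partial g_2}$ are the two eigenvalues of $\hat A/c$.
\end{prop}

Locally, $Y_n$ differs from the solution of Lemma \ref{wkb} by a periodic matrix, that is, by a Laurent series in $z$. Its coefficients depend on $n$, and we have to replace them by constants. To this end we compare the sequence with an independent copy of itself, using the argument of Proposition \ref{unique}.

We first set up the algebra. Let $\mathcal K$ be the ring of complex sequences $\alpha=(\alpha_n)$ for which $\|\alpha\|=\limsup|\alpha_n|^{\e_n}$ is finite. On $\mathcal K\otimes_\C\mathcal K$ use the infimum of $\max_l\|\alpha_l\|\|\alpha_l'\|$ over all representations $\sum_l\alpha_l\otimes\alpha'_l$. Both seminorms are submultiplicative and ultrametric, and they are unchanged under multiplication by non-zero complex numbers. For $\rho\in\R$, let $\mathcal K_\rho$ and $\mathcal L_\rho$ be the completions of the rings of Laurent polynomials over $\mathcal K$ and over $\mathcal K\otimes\mathcal K$ with respect to
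$$
\Big|\sum_k\phi_kz^k\Big|_\rho=\max_k\|\phi_k\|e^{2\pi k\rho}.
$$
The maps $\alpha\mapsto\alpha\otimes1$ and $\alpha\mapsto1\otimes\alpha$ induce contractive homomorphisms $\iota_1,\iota_2:\mathcal K_\rho\to\mathcal L_\rho$. They agree on series with constant coefficients.

Suppose $\phi_n$ is $i\e_n$-periodic, holomorphic and bounded by $e^{C/\e_n}$ in a fixed vertical strip around $\re\la=\rho$. Expand it in powers of $z$, noting that $|z|=e^{2\pi\re\la/\e_n}$. By Cauchy's estimates, the terms of the resulting series over $\mathcal K$ decay geometrically, locally uniformly in $\rho$. So $(\phi_n)$ defines an element $\phi\in\mathcal K_\rho$, compatibly with sums and products, and
\begin{equation}\label{gauss}
|\phi|_\rho=\limsup_{n\to\infty}\Big(\max_{\re\la=\rho}|\phi_n|\Big)^{\e_n}.
\end{equation}
The maximum may be taken over any vertical segment of length $\e_n$ on this line.

\begin{proof}[Proof of Proposition \ref{exist}]
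Let $\la_0\in\C_+\setminus\mathcal E$, and let $O$ be a small disc around it that meets the imaginary axis only if $\la_0$ lies on it. Lemma \ref{wkb} applies to $B_n\to\hat A/c$ and gives solutions $W_n$ on $O$. Put $g_j=\re\Phi_j$. Let $J=E$ if $\la_0\in(0,i)$, and $J=I$ otherwise.

The matrix $Y_nJ(z)$ is holomorphic in $O$ by Proposition \ref{difference}. It is bounded by $e^{C/\e_n}$; for $J=E$, use the maximum principle between horizontal lines on which $z<0$. Its determinant is $qa$ or, by the reflection formula,
$$
-\frac{qa}{1-z}=\frac i{2\pi}\,\frac{\Gamma(\frac12-\frac{i\la}\e)^2\,\Gamma(\frac12+\frac{i\la+1}\e)}{\Gamma(\frac12-\frac{i\la-1}\e)}.
$$
In both cases Stirling's formula shows that $\e_n\log|\det Y_nJ|$ converges uniformly in $O$. The limit is harmonic and equals $b_J=b+\val{\det J}$. Thus
$$
\Xi_n=W_n^{-1}Y_nJ(z)
$$
and its inverse are periodic and bounded by $e^{C/\e_n}$. They define matrices $\Xi^{\pm1}$ over $\mathcal K_\rho$. Here and below $\rho=\re\la$ with $\la\in O$.

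\medskip
{\it Step 1: comparison.} We claim that
\begin{equation}\label{self}
d(\la):=\max_{j,k}\left(g_j(\la)-g_k(\la)+\log\big|\big(\iota_1(\Xi)\,\iota_2(\Xi^{-1})\big)_{jk}\big|_\rho\right)\le0 .
\end{equation}
The norms in \eqref{self} are locally uniform limits of norms of Laurent polynomials, so they are continuous and logarithmically convex in $\rho$. Hence $e^d$ is continuous, and $d$ is subharmonic or identically $-\infty$ in $O$.

The function $d$ does not depend on the choices made. If $\tilde W_n$ is another solution as in Lemma \ref{wkb}, then $\Upsilon_n=\tilde W_n^{-1}W_n$ is periodic, and \eqref{gauss} gives
$$
|\Upsilon_{jk}|_\rho\le e^{g_k(\la)-\tilde g_j(\la)},\qquad|(\Upsilon^{-1})_{jk}|_\rho\le e^{\tilde g_k(\la)-g_j(\la)}.
$$
So replacing $(\Xi,g)$ by $(\Upsilon\Xi,\tilde g)$ does not increase $d$, and by symmetry it does not change it. Two discs with different $J$ overlap only where $\rho\ne0$. There $J^{\pm1}$ are convergent series with constant coefficients, so $J$ cancels from \eqref{self}. Thus $d$ is defined on all of $\C_+\setminus\mathcal E$.

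For $\rho\ne0$ we may therefore compute $d$ with $J=I$. Put $\vartheta_1=\im\theta$ and $\vartheta_2=\pi\rho-\im\theta$. From $|m_j|\le1$ and \eqref{gauss} we get
$$
|\Xi_{jl}|_\rho\le e^{\vartheta_l-g_j},\qquad|(\Xi^{-1})_{lk}|_\rho\le e^{g_k+\vartheta_{3-l}-b}.
$$
Hence $d\le\vartheta_1+\vartheta_2-b=-\beta$, and by continuity this holds for $\rho=0$ too. The points of $\mathcal E$ are then removable, and the maximum principle proves \eqref{self}.

\medskip
{\it Step 2: constant coefficients.} Put $\rho_0=\re\la_0$. Truncate the columns of $\Xi^{-1}$ to Laurent polynomials $\gamma_1,\gamma_2$ over $\mathcal K$. If we keep enough terms and reduce $O$, then the ultrametric inequality and \eqref{self} give
\begin{gather}
e^{g_j(\la)}\big|(\iota_1(\Xi)\iota_2(\gamma_k))_j\big|_\rho\le e^{g_k(\la)},\qquad\la\in O,\label{trunc1}\\
|\det(\gamma_1,\gamma_2)|_{\rho_0}=|\det\Xi^{-1}|_{\rho_0}=e^{(g_1+g_2-b_J)(\la_0)}.\label{trunc2}
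\end{gather}
The coefficients of $\gamma_1,\gamma_2$ span a finite-dimensional complex subspace of $\mathcal K$. Its intersections with the subspaces $\mathcal K^{<s}=\{\alpha \mid \|\alpha\|<s\}$ form a finite flag. Choose a basis $(\alpha_l)$ adapted to this flag and write
$$
\gamma_k=\sum_l\alpha_lh_{k,l},\qquad h_{k,l}\in\C[z,z^{-1}]^2.
$$
If $s=\|\alpha_l\|>0$, then the $l$-th coordinate extends to a linear functional $\ell:\mathcal K\to\C$ that vanishes on $\mathcal K^{<s}$. By the definition of the tensor seminorm, $\mathrm{id}\otimes\ell$ induces a map $\mathcal L_\rho\to\mathcal K_\rho$ of norm at most $1/s$. Applying it to \eqref{trunc1}, we obtain
\begin{equation}\label{descent}
e^{g_j(\la)}|(\Xi h_{k,l})_j|_\rho\le e^{g_k(\la)}/\|\alpha_l\|,\qquad\la\in O.
\end{equation}
Expanding the determinant in \eqref{trunc2}, we find indices $l_1,l_2$ with $\|\alpha_{l_k}\|>0$ such that $H_0=(h_{1,l_1},h_{2,l_2})$ and $\tilde g_k=g_k-\log\|\alpha_{l_k}\|$ satisfy
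\begin{equation}\label{reverse}
b_J+\val{\det H_0}\ge\tilde g_1+\tilde g_2\quad\text{at }\la_0.
\end{equation}

\medskip
{\it Step 3: the charts.} Put $H=JH_0$. Since $Y_nJ=W_n\Xi_n$, it follows from \eqref{descent}, \eqref{gauss} and Hartogs' lemma that
\begin{equation}\label{subexp}
\big\|Y_nH(z)\diag(e^{-\tilde g_1/\e_n},e^{-\tilde g_2/\e_n})\big\|\le e^{o(1/\e_n)}
\end{equation}
locally uniformly in $O$. Taking determinants gives $b_J+\val{\det H_0}\le\tilde g_1+\tilde g_2$ off the axis, and so in all of $O$. The left-hand side is subharmonic and the right-hand side is harmonic. By \eqref{reverse} and the maximum principle they are equal. If $O$ meets the axis, this forces $\det H_0$ to be a monomial. So $(O,H,\tilde g_1,\tilde g_2)$ is a chart, and $e^{2i\partial\tilde g_j}=e^{i\Phi_j'}$ are the eigenvalues of $\hat A/c$.

The equality also shows that the inverse of the matrix in \eqref{subexp} has norm at most $e^{o(1/\e_n)}$. Off the axis, $\e_n\log|Y_nh(z)|$ therefore converges locally uniformly to the function that \eqref{chart} assigns to this chart. In particular these functions agree on overlapping charts, also on the axis by continuity. Finally, \eqref{normalization} follows from $|m_j|\le1$.
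\end{proof}

\subsection{Proof of Theorem \ref{scurves}}

Existence and uniqueness are given by Propositions \ref{exist} and \ref{unique}. In a chart from Proposition \ref{exist}, $u_h$ coincides near almost every point with $g_j+2\pi l\re\la$ for some $j$ and some integer $l$. Hence
\begin{equation}\label{eigen}
c\,e^{2i\partial u_h}\ \text{ is an eigenvalue of $\hat A$ almost everywhere.}
\end{equation}
As $\det\hat A=-(\la^2+1)$, this determines $F$ from the $g$-system. So $F$, $\mathcal D$ and $\mathcal E$ depend only on $(x,t)$, and i) follows. We define $R_{x,t}$ as the monic polynomial with simple zeros at the zeros of odd order of $\mathcal D$. By Proposition \ref{finitegap} there are finitely many of these, and each of the polynomials $P$ is $R_{x,t}$ times a square.

The functions $u_{e_1}$ and $u_{e_2}$ are subharmonic, because $H^{-1}$ is a Laurent polynomial in every chart that meets the axis. They satisfy \eqref{normalization} and $u_{e_1}+u_{e_2}\ge b$. Thus $u_{e_1}-\im\theta$ lies between $\beta$ and $0$, and by the Riesz representation
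\begin{equation}\label{green}
u_{e_1}=\im\theta-G^\mu,\qquad0\le G^\mu\le-\beta .
\end{equation}
For $|\la|>r_0$, the bound \eqref{vbound} gives $u_{e_1}+u_{e_2}=b$, so both functions are harmonic there and $\mu$ has bounded support. The function $\omega$ in ii) is $c\,e^{2i\partial u_{e_1}}$, so \eqref{quadratic} is a case of \eqref{eigen}. This proves ii).

Consider a point of $\supp\mu$ that lies neither on the axis nor in the finite set $\mathcal E\cap\overline{D_{r_0}(0)}$. Near it, $u_{e_1}$ is the maximum of two harmonic functions $g_j+2\pi l_j\re\la$. Their sum is $\beta+k\pi\re\la$ with $k$ odd. Their difference $\phi$ has non-zero gradient, because the eigenvalues of $\hat A$ are distinct. Thus $G^\mu+\frac12\varphi_k=-\frac12|\phi|$, and $\supp\mu$ is locally the analytic arc $\phi=0$. This proves iii).

For iv), let a multiple zero $\la_0$ of $\mathcal D$ lie in a chart $(O,H,g_1,g_2)$ of the $g$-system. Let $h_1,h_2$ be the columns of $H$, and write $u_{h_j}=g_j=\re\Phi_j$ with $\Phi_j$ holomorphic. By \eqref{eigen}, each $e^{i\Phi_j'}$ is an eigenvalue of $\hat A/c$. Their product is $e^{2i\partial b}$, as in every chart, so they are the two eigenvalues. In particular they are distinct on a small circle around $\la_0$.

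On compact subsets of $O$ the vectors $\tilde m_j=Y_nh_j(z)e^{-\Phi_j/\e_n}$ are holomorphic for large $n$, and $\e_n\log|\det(\tilde m_1,\tilde m_2)|\to0$ uniformly. The subharmonic functions $\e_n\log|\tilde m_j|$ are bounded above and tend to zero a.e., so they are at most $o(1)$ by the submean inequality. After division by constants of size $e^{o(1/\e_n)}$ we have $|\tilde m_j|\le1$. These vectors satisfy \eqref{Bm} with $\omega_j\to e^{i\Phi_j'}$. Apply Lemmas \ref{pointwise} and \ref{local} along the circle, with $\mathcal N=\emptyset$ and with $\eta$ and $r$ small and fixed. They show that the projections onto $\tilde m_1$ along $\tilde m_2$ are bounded on the circle, and hence inside it. A limit of them is a holomorphic rank one projection that commutes with $\hat A$, and so with $L$. Thus the non-zero traceless matrix $L(\la_0)$ is diagonalizable, which means that $P(\la_0)\ne0$. Since $P$ is real and divides $\mathcal D$, its zeros are simple, and $P=R$. \qed

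\section{Proof of Theorem \ref{main}}\label{sec:proof}

\subsection{Parts i) and ii)}

Part i) is Corollary \ref{amplitude}. Part ii) has been proved in Sections \ref{sec:local} and \ref{sec:g}, except for the parity of $\mathfrak g$.

By \eqref{green}, $G^\mu$ extends by odd reflection to a harmonic function in $|\la|>r_0$. So $\omega$ extends holomorphically to this domain, and on the real line it is real with the sign of $\la$. The other root of \eqref{quadratic} has the opposite sign, so $2\omega-F$ has the sign of $\la$ too. On the other hand, $2\omega-F$ is the product of $\sqrt R\sim\la^{\mathfrak g+1}$ and an entire square root of $\mathcal D/R$, and the latter has constant sign on $\R$. Hence $\mathfrak g+1$ is odd. In particular $\deg R\ge2$.

\subsection{The Whitham equations}

Let $\hat\psi$ be a limit of \eqref{rescaled}, and write $P=RR_1^2$ with $R_1$ monic. For a point $(\la,y)$ of $\mathcal R$, let $f$ be an eigenvector of $L(\la;0,0)$ with eigenvalue $yR_1(\la)$, and put
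$$
\chi(X,T)=\log\frac{|\hat S(X,T,\la)f|}{|f|}.
$$

\begin{lem}\label{average}
On the sheet of $\infty^+$ over $|\la|\ge3r_0$ we have
$$
\chi=X\im p+T\im\Omega+\Boh(1),\qquad\text{and}\qquad\int_0^X|\hat\psi(s,0)|^2ds=\mathcal IX+\Boh(1),
$$
with constants that depend only on $(x,t)$. Moreover $|\im p|\le|\im\la|$ on $\mathcal R$.
\end{lem}

\begin{proof}
Fix $X,T$ and consider $\delta=\chi-X\im p-T\im\Omega$ as a function on $\mathcal R$. Near $\infty^+$, the vector $\hat Sf$ spans the range of $\hat\Pi$. So it has the form $\phi\,(1,w)^T$ with $w=\overline{\hat\psi}/(2i\la)+\Boh(\la^{-2})$, and
$$
\partial_X\log\phi=-i\la+\frac{|\hat\psi|^2}{2i\la}+\Boh(\la^{-2}),\qquad\partial_T\log\phi=-i\la^2+\Boh(\la^{-1}).
$$
Thus $\delta$ is smooth at $\infty^+$ and vanishes there. For $T=0$ its linear part in $1/\la$ is
\begin{equation}\label{linear}
\frac12\left(\int_0^X|\hat\psi(s,0)|^2ds-\mathcal IX\right)\im\frac1\la .
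\end{equation}
Since $\det\hat S=1$, the values of $\chi$ on the two sheets add up to $\log\|\hat\Pi(\la;X,T)\|-\log\|\hat\Pi(\la;0,0)\|$. So $\delta$ is smooth at $\infty^-$ as well.

The eigenline of $L(\la;X,T)$ is the map $(L_{12}:yR_1-L_{11})$ from $\mathcal R$ to the projective line, and its degree is at most $2N$. The Laplacian of $\delta$ is a fixed multiple of the difference between the pull-backs of the spherical area by the maps at $(X,T)$ and at $(0,0)$. So its total variation is at most $CN$. By \eqref{LPi}, its density is uniformly bounded on the sheet of $\infty^+$ over $2r_0\le|\la|\le\infty$. Green's representation formula on $\mathcal R$, together with $\delta(\infty^+)=0$, now shows that $\delta$ is bounded in $L^1(\mathcal R)$, and that $\delta$ and its gradient are bounded on this sheet over $3r_0\le|\la|\le\infty$. The bounds depend only on $(x,t)$. In view of \eqref{linear}, this proves the two asymptotic formulas. The last claim follows from $|\chi(X,0)|\le|X||\im\la|$ on letting $X\to\infty$.
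\end{proof}

To prove iii), fix $\la\in\C_+$ with $|\la|\ge3r_0$ and put $\Psi_\e(x,t)=\e\log|f_1(x,t,\la)|$. Its gradient is locally bounded, uniformly in $\e$, by Corollary \ref{amplitude}. Recall that $f_1$ spans the range of $\Pi$. By compactness and Lemma \ref{average}, for every $(x_0,t_0)$ and every $X>0$,
\begin{equation}\label{quotient}
\limsup_{\e\to0,\ (x,t)\to(x_0,t_0)}\left|\frac{\Psi_\e(x+\e X,t)-\Psi_\e(x,t)}{\e X}-\im p_{x_0,t_0}(\la)\right|\le\frac{C(x_0,t_0)}X .
\end{equation}
A difference quotient with step $kX$ is an average of $k$ quotients with step $X$. Applying \eqref{quotient} at a point near $(x_0,t_0)$ with step $kX$, and letting $k\to\infty$ and then $X\to\infty$, we see that $\im p$ is continuous in $(x,t)$. For fixed $X$, the quotient in \eqref{quotient} and $\partial_x\Psi_\e$ have the same weak limit points. Hence $\partial_x\Psi_\e\to\im p$ weakly, in the plane and also for each fixed $t$.

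In the same way $\im\Omega$ is continuous and $\partial_t\Psi_\e\to\im\Omega$ weakly, which gives \eqref{whitham}. The argument for the $x$-derivative, applied to $\int_0^x|\psi_\e|^2$ in place of $\Psi_\e$, proves the statements about $\mathcal I$.

\subsection{The genus is unbounded}

We first show that the mass does not disperse.

\begin{lem}\label{tight}
For every $t$ we have $\max_{|x|\le2}\mathcal I(x,t)\ge1/4$.
\end{lem}

\begin{proof}
Let $1/\e$ be an integer, so that $\psi_\e$ is a pure multisoliton \cite{SY}. With $\la_j=i\kappa_j$, the formula of Zakharov and Shabat \cite{ZS} reads
$$
|\psi_\e|^2=\e^2\partial_x^2\log\tau,\quad\tau=\det(I+M\overline M),\quad M_{jk}=\frac{\nu_j}{\kappa_j+\kappa_k},\quad\nu_j=\frac{(-1)^je^{2i\theta(\la_j)/\e}}{ia'(\la_j)}.
$$
By the Cauchy-Binet formula, $\tau$ is a sum of products $\prod_{j\in J}\nu_j\prod_{k\in J'}\bar\nu_k$ with $|J|=|J'|$ and with non-negative constant coefficients. The moduli $|\nu_j|$ do not depend on $t$. At $t=0$ the $\nu_j$ are real and of one sign, because the numbers $ia'(\la_j)$ are real and alternate in sign. Hence $\tau(0,t)\le\tau(0,0)$, that is,
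$$
\int_0^\infty x|\psi_\e(x,t)|^2dx\le\int_0^\infty x\sech^2x\,dx=\log2 .
$$
Since $\psi_\e$ is even and has mass $2$, its mass in $[-2,2]$ exceeds $1$. The lemma follows from part iii).
\end{proof}

Suppose that iv) is false. Then there are $t_k\to\infty$ and $|x_k|\le2$ such that $\mathcal I(x_k,t_k)\ge1/4$ and the polynomials $R_k=R_{x_k,t_k}$ have a fixed degree. Their zeros are bounded, so we may assume that $R_k\to R_\infty$.

We claim that $R_\infty$ is a square. Its real zeros have even order, since $R_\infty\ge0$ on $\R$. Around a zero in $\C_+$, take a small annulus in $\C_+$ that avoids $i$. Let $\omega_\pm$ be the roots of \eqref{quadratic} at $(x_k,t_k)$. For large $k$ they are holomorphic and non-zero on each disc in the annulus. So $\phi_k=t_k^{-1}\log|\omega_+/\omega_-|$ is harmonic there, and it changes sign together with $\sqrt{R_k}$. By \eqref{green}, the gradient of $G^\mu$ is bounded in $L^1_{loc}(\C_+)$, uniformly in $(x,t)$. The formula for $\omega$ and the identity $\omega_+\omega_-=-(\la^2+1)$ then give
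$$
|\phi_k|\to4|\re\la|\quad\text{in }L^1_{loc}(\C_+).
$$
Being harmonic, one of the two branches $\pm\phi_k$ is therefore locally uniformly close to $4\re\la$ on each disc. This singles out a branch on the whole annulus. So $\sqrt{R_k}$ is single-valued there, and the zero has even order. As $R_\infty$ is real, the claim follows.

Consequently, outside arbitrarily small discs around the zeros of $R_\infty$, the surface $y^2=R_k$ splits into two sheets for large $k$. On the sheet of $\infty^+$, the function $\im p-\im\la$ is harmonic, also at infinity, where it vanishes. By Lemma \ref{average} its modulus is at most $2|\im\la|$. So these functions form a normal family. Each limit has removable singularities at the zeros of $R_\infty$ and vanishes at infinity, so it is zero by Liouville's theorem. In particular $\mathcal I(x_k,t_k)\to0$, which is a contradiction. This proves iv) and completes the proof of Theorem \ref{main}. \qed

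\end{document}
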